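\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{float}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Maj}{Maj}

\floatstyle{boxed}
\newfloat{Protocol}{H}{pro}

\title{Upper Bounds for Linear Operators:\\ Non-Linear Pre-Processing Gives an Exponential Speed-Up}
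\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given $M \in \F^{m \times n}$, we want to encode a vector $X \in \F^n$ in $s$ bits so that each $\ip{M_i,X}$ can be recovered from $t$ of them. If the encoding is linear, a random $M$ needs $t = \Omega(n/\log m)$ already for $s = m/2$. A long-standing conjecture says that non-linear encodings do not do much better. We show that they do exponentially better. There is a constant $C$ such that, for all $m \geq 2^{\log^C n}$, \emph{every} operator has a non-adaptive data structure with
$$
s = o(m) \qquad \text{and} \qquad t \leq \log^C n .
$$
For most operators this is optimal up to the value of $C$.

We also determine the complexity of the Multiphase Communication Game for Inner Product, up to a $\polylog(n)$ factor, for the same $m$ and all advice lengths $m^{1-1/\log^C n} \leq s \leq m/2$. The answer is $\min\{n, \log(m/s)\}$. In this range, Ko's logarithmic lower bound is therefore essentially the truth.

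The same construction computes every such operator with $m \cdot \polylog(n)$ wires and arbitrary gates, whereas linear gates need $\Omega(mn/\log m)$ wires. It also gives a deterministic word RAM algorithm for online matrix-vector multiplication over $\F$ that takes worst-case time $N^2/2^{(\log N)^{\Omega(1)}}$ per vector. To our knowledge, only polylogarithmic savings were known over $\F$.
\end{abstract}

\newpage

\section{Introduction}

The following question recurs in circuit complexity, data structures and coding theory.
\begin{quote}
When the function to be computed is linear, how much can be gained from non-linear operations?
\end{quote}
The expected answer is ``very little.'' This expectation is one reason to study linear circuits and matrix rigidity \cite{Lup56,Val77}. Jukna and Schnitger \cite{JS10,JS11} raised the question for circuits with arbitrary gates, and Dvir, Golovnev and Weinstein \cite{DGW19} discuss its analogue for data structures.

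We work in the \textbf{cell-probe model} \cite{Yao81} with one-bit cells. Fix $M \in \F^{m\times n}$, with rows $M_1,\ldots,M_m$. A data structure for $M$ encodes each $X \in \F^n$ in $s$ bits. On query $i \in [m]$, it returns $\ip{M_i,X}$ after probing at most $t$ of these bits. Computation is free.

There are two obvious solutions. We can store all the answers ($s=m$, $t=1$), or we can store $X$ ($s=t=n$). If each stored bit must be a linear function of $X$, then most operators admit little in between: counting gives $t = \Omega(n/\log m)$ as soon as $s \leq m/2$. The conjecture is that a comparable bound holds for arbitrary pre-processing.

\paragraph{Previous Results}
For arbitrary pre-processing, the known lower bounds are logarithmic. Ko \cite{Ko25} proved that a random operator requires
\begin{equation}\label{eq:ko}
t \geq \Omega\bigl(\min\{\log(m/s),\ n/\log s\}\bigr),
\end{equation}
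and presented this as evidence for the conjecture. A counting argument gives roughly $t \geq \log n$ (Proposition~\ref{prop:counting}). Unless $m/s$ is exponentially large, both bounds are exponentially smaller than the bound for linear data structures. Much stronger bounds hold for random \emph{non-linear} queries \cite{Mil93}.

On the other side, the data structure of Kedlaya and Umans \cite{KU11} for polynomial evaluation is non-linear and has no known linear counterpart. It applies to one highly structured operator. We know of no previous data structure that beats the linear bound for a random operator.

\subsection{Further Connections}

\subsubsection{Multiphase Program}

\Patrascu~\cite{Pat10} proposed the following game, with Disjointness in place of Inner Product, as a route to polynomial lower bounds for dynamic data structures.

\begin{definition}[Multiphase Communication Game]
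Merlin sees $M \in \F^{m\times n}$ and $X \in \F^n$. Alice sees $M$ and $i \in [m]$. Bob sees $X$ and $i$. Merlin sends $s$ bits of advice to Bob. Alice and Bob then exchange at most $t$ bits, after which Alice must output $\ip{M_i,X}$. All players are deterministic.
\end{definition}

The communication form of the Multiphase Conjecture says that $t$ must be polynomial in $n$ for a suitable polynomial $m$ and short advice. Such bounds are known for restricted protocols \cite{CEEP12,KW20,DL20}. Another restricted game underlies the recent $\Omega((\log n/\log\log n)^2)$ dynamic lower bound \cite{Ko26}. For unrestricted protocols, the argument behind \eqref{eq:ko} gives $t = \Omega(\log(m/s))$ when $n$ is large enough \cite{Ko25}.

\subsubsection{Other Connections}

In online matrix-vector multiplication \cite{HKNS15}, an $N \times N$ matrix is pre-processed and then multiplied by vectors that arrive one at a time. Williams \cite{Wil07} achieved time $O(N^2/\log^2 N)$ per vector over finite semirings. Larsen and Williams \cite{LW17} obtained amortized time $N^2/2^{\Omega(\sqrt{\log N})}$ over the Boolean semiring, but their method does not apply to $\F$.

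Non-linear schemes are known to beat linear ones in index coding \cite{LS09} and in conditional disclosure of secrets \cite{LVW17}. The second of these is the starting point of our construction.

\subsection{Our Result}

We show that the logarithmic lower bounds are close to the truth, and that the bound for linear data structures is exponentially far from it. Logarithms are in base $2$.

\begin{theorem}[Main]\label{thm:main}
There is a constant $C$ with the following property. Let $n \geq 2$, $K \geq 2$ and $0<\eps\leq 1/2$, and suppose that $\log m \geq \eps^{-C}\log(nK)$. Then every $M \in \F^{m\times n}$ has a non-adaptive data structure with
$$
s \leq m/K \qquad\text{and}\qquad t \leq n^{\eps}\,(K/\eps)^{C}.
$$
\end{theorem}

The parameter $\eps$ need not be constant. Taking $\eps = 1/\log n$ and $K = \log n$ gives
\begin{equation}\label{eq:ours}
s \leq \frac{m}{\log n} \quad\text{and}\quad t \leq \polylog(n), \qquad \text{for all } m \geq 2^{(\log n)^{C+2}}.
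\end{equation}
In the communication game, the dependence on $K$ becomes logarithmic.

\begin{theorem}\label{thm:game}
There is a constant $C$ with the following property. Let $n \geq 2$, $K \geq 2$ and $0<\eps\leq 1/2$, and suppose that $\log m \geq \eps^{-C}\log(nK)$. Then the Multiphase Communication Game has a protocol with
$$
s \leq m/K \qquad\text{and}\qquad t \leq n^{\eps}\,\eps^{-C} \log K,
$$
in which Bob sends a single message to Alice.
\end{theorem}

\subsubsection{Implications}

\paragraph{Static Data Structures}
Let $m = 2^{\Theta((\log n)^{C+2})}$ be as in \eqref{eq:ours}. For most operators, the best query time with space $m/\log n$ is $n/\polylog(n)$ or more with linear pre-processing. With arbitrary pre-processing it is $(\log n)^{\Theta(1)}$. The lower bounds here are from Proposition~\ref{prop:counting}. The upper bound extends to many non-linear problems.

\begin{corollary}\label{cor:other}
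For a constant $C'$, all large $n$ and all $m \geq 2^{(\log n)^{C'}}$, the following problems have data structures with $s \leq m/\log n$ and $t \leq \polylog(n)$.
\begin{enumerate}[label=(\alph*),nosep]
\item Any problem with $m$ Boolean queries whose query-by-input matrix of answers has rank at most $n$ over $\F$.
\item Deciding whether the input $X \subseteq [n]$ is disjoint from a queried set among $m$ fixed subsets of $[n]$.
\end{enumerate}
\end{corollary}

Part (a) covers any $m$ polynomials of degree $d$ in $\nu$ variables over $\F$, with $n = (\nu+1)^d$.

\paragraph{Multiphase Communication Game}
Theorem~\ref{thm:game} with $\eps = 1/\log n$ matches Ko's lower bound for the game, which we state and prove in a sharp form as Proposition~\ref{prop:gamelb}.

\begin{corollary}\label{cor:tight}
For a constant $C'$, let $n \geq 4$, $m \geq 2^{(\log n)^{C'}}$ and $m^{1-1/(\log n)^{C'}} \leq s \leq m/2$. The least communication $t$ that suffices with $s$ bits of advice satisfies
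$$
\min\{n,\ \log(m/s) - 1\} \ \leq\ t \ \leq\ \min\{n,\ \log(m/s) \cdot (\log n)^{C'}\}.
$$
\end{corollary}

So in this range no argument that applies to the game can improve on $\log(m/s)$ by more than a $\polylog(n)$ factor.

\paragraph{Circuit Complexity}
For quasi-polynomial $m$, most operators need $n/\polylog(n)$ wires per output if the gates are linear. With arbitrary gates, $\polylog(n)$ wires per output suffice for every operator. See Section~\ref{sec:circuits}.

\paragraph{Online Matrix-Vector Multiplication}
Our query algorithms read so few bits that they can be tabulated. This turns the construction into an actual algorithm.

\begin{theorem}\label{thm:omv}
There is a constant $\delta>0$ such that a deterministic word RAM with $\Theta(\log N)$-bit words can pre-process any $M \in \F^{N\times N}$ in time $N^{2+o(1)}$, and then compute $MX$ for any $X \in \F^N$ in worst-case time $O\bigl(N^2/2^{(\log N)^{\delta}}\bigr)$.
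\end{theorem}

\paragraph{What Is Not Proved}
Polylogarithmic query time needs quasi-polynomially many queries. For $m=n^c$ we only obtain $t = n^{\eps}$ with $\eps = c^{-\Omega(1)}$, and we do not reach $s = m^{0.99}$. In particular, we do not refute the Multiphase Conjecture, which allows the exponent to depend on $c$. The logarithmic dependence on $m/s$ is proved for the game only. The constant $C$ is enormous, and we have not tried to reduce it.

\subsubsection{Technical Contribution}

All our results come from one decomposition. We index the rows of $M$ by a set $U$ and write
\begin{equation}\label{eq:decomp}
\ip{M_u,X} \ =\ g_u(\pi_u X) + e_u(X).
\end{equation}
Here $\pi_u$ is a linear map with few output bits, and the error vector $(e_u(X))_{u\in U}$ always lies in a linear code of low rate. The maps $\pi_u$ and the code do not depend on $M$. We store the error vector succinctly, together with the values $\pi_u X$. The non-linearity is in the decoders $g_u$, and hence in the errors. The decomposition is built in four steps.

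\begin{enumerate}
\item \emph{A gadget of constant size.} Over $\F$, a linear form is the quadratic form of any symmetric matrix with the right diagonal. The off-diagonal entries are free. We use this freedom to obtain \eqref{eq:decomp} with quadratic decoders, where $\pi_u$ drops one dimension out of $32$ and the code has rate below $1/128$. Linear decoders would need rate about $1/32$.

\item \emph{Tensor powers.} Non-linear constructions do not usually tensor. This one does, since a Kronecker product of symmetric matrices is symmetric. A tensor power reduces $n$ variables to $n^{1-\Omega(1)}$ variables.

\item \emph{Iteration.} The decoder is now a sum of products of two linear forms. We repeat the construction on each factor, using fresh coordinates of the index $u$. Each round doubles the number of factors and shrinks the logarithm of the number of variables by a constant factor. After $O(\log\log n)$ rounds, everything is polylogarithmic.

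\item \emph{Majority.} A homogenized majority of $O(\log K)$ independent decoders lowers the rate of the code to $1/K$.
\end{enumerate}

Several ingredients have precedents. The identity behind Step~1 is a form of the cube-root private information retrieval protocol \cite{CGKS98,WY05} in characteristic two. Liu, Vaikuntanathan and Wee \cite{LVW17} used that protocol to beat linear schemes with quadratic reconstruction. In Step~2 we split the terms of a tensor power by Hamming weight, as in the non-rigidity theorem of Alman and Williams \cite{AW17} and the data structure of Alman and Vassilevska Williams \cite{AV26} for thin matrix products. Step~4 adapts the idea of Ball, Podolskii and Prior \cite{BPP26} of evaluating a homogenized flat polynomial on noisy copies of a bit. To our knowledge, the formulation through symmetric matrices and its use in Steps~2 and~3 are new. All proofs below are self-contained.

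\section{Preliminary}

We write $[P]$ for the indicator of a statement $P$, and $\Bin(k,p)$ for a binomial random variable.

\subsection{Codes and Tensor Products}

A \emph{code} on a finite set $\Gamma$ is a subspace $A \subseteq \F^\Gamma$, and $\rate(A) = \dim A/|\Gamma|$. We identify $(\F^\Gamma)^{\otimes k}$ with the space of functions on $\Gamma^k$.

\begin{definition}[Threshold Space]
For subspaces $W_1,\ldots,W_k \subseteq \F^q$, let $\Th_r(W_1,\ldots,W_k)$ be the span of all $v_1\otimes\cdots\otimes v_k \in (\F^q)^{\otimes k}$ such that $v_a \in W_a$ for at least $r$ indices $a$. For a code $A$ on $\Gamma$, we write $A^{k,r}$ for the code $\Th_r(A,\ldots,A)$ on $\Gamma^k$.
\end{definition}

\begin{fact}\label{fact:threshold}
For each $a$, extend a basis of $W_a$ to a basis of $\F^q$. Then $\Th_r(W_1,\ldots,W_k)$ is spanned by those products of basis vectors whose $a$-th factor lies in $W_a$ for at least $r$ indices $a$. Hence, if every $W_a$ has dimension $pq$, then
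$$
\frac{\dim \Th_r(W_1,\ldots,W_k)}{q^k} \ =\ \Pr[\Bin(k,p) \geq r] \ \leq\ \binom{k}{r}p^r .
$$
\end{fact}
\begin{proof}
Expand each factor of a spanning tensor in the chosen basis. A factor that lies in $W_a$ uses only basis vectors of $W_a$.
\end{proof}

The case $r=1$ has a concrete description. A \emph{line in direction $a$} is a subset of $\Gamma^w$ obtained by fixing all coordinates except the $a$-th. A function lies in $A^{w,1}$ exactly when it is a sum $e_1+\cdots+e_w$ in which $e_a$ restricts to a codeword of $A$ on every line in direction $a$. In particular,
\begin{equation}\label{eq:sumcode}
A^{w,1}\otimes \F^{\Gamma^{w'}} \ +\ \F^{\Gamma^w}\otimes A^{w',1} \ =\ A^{w+w',1}.
\end{equation}
By convention, $\Gamma^0$ is a single point and $A^{0,1} = \{0\}$.

\begin{fact}[Chernoff Bound]\label{fact:chernoff}
If $Y$ is binomial with mean $\mu$, then $\Pr[Y \leq \mu/2] \leq e^{-\mu/8}$ and $\Pr[Y\geq 2\mu] \leq e^{-\mu/3}$.
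\end{fact}

\subsection{Symmetric Matrices}

For a subspace $V \subseteq \F^q$, we regard $V \otimes V$ as the span of the matrices $v\,v'^{\,T}$ with $v,v' \in V$. These are exactly the matrices whose rows and columns all lie in $V$. We write $\diag(S) \in \F^q$ for the diagonal of a $q\times q$ matrix $S$.

\begin{fact}\label{fact:sym}
If $S$ is a symmetric matrix over $\F$, then $x^T S x = \ip{\diag(S),x}$ for all $x$. If $S$ and $S'$ are symmetric, then so is their Kronecker product $S\otimes S'$, and $\diag(S\otimes S') = \diag(S)\otimes\diag(S')$.
\end{fact}
\begin{proof}
The off-diagonal terms of $x^TSx$ cancel in pairs, and $x_a^2=x_a$. The second statement follows from $(S\otimes S')_{(a,a'),(b,b')} = S_{ab}S'_{a'b'}$.
\end{proof}

\section{Main Proof}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:game}. We construct gadgets with quadratic decoders in Section~\ref{sec:gadget}, iterate them in Section~\ref{sec:iterate}, and lower the rate in Section~\ref{sec:majority}. The parameters are set in Section~\ref{sec:combine}.

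\subsection{Symmetric Gadgets}\label{sec:gadget}

\begin{definition}[Gadget]
A \emph{gadget of dimension $q$} consists of a finite set $\Gamma$, a code $A$ on $\Gamma$, and subspaces $V_u \subseteq \F^q$ for $u \in \Gamma$, with the following property. For every family of vectors $(\ell_u)_{u\in\Gamma}$ in $\F^q$, there are $q \times q$ matrices $C_u$ and $G_u$ such that
\begin{enumerate}[label=(G\arabic*),nosep]
\item $C_u+G_u$ is symmetric and has diagonal $\ell_u$;
\item $G_u \in V_u\otimes V_u$;
\item each entry of $C_u$, as a function of $u$, is a codeword of $A$.
\end{enumerate}
\end{definition}

These conditions are linear, so it is enough to check them on a spanning set of families. By Fact~\ref{fact:sym}, they give
\begin{equation}\label{eq:gadget}
\ip{\ell_u,x} \ =\ x^TG_ux + x^TC_ux \qquad\text{for all } x \in \F^q .
\end{equation}
The first term is a sum of products of two linear forms from $V_u$. For each fixed $x$, the second term is a codeword of $A$.

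\subsubsection{The Base Gadget}

\begin{lemma}\label{lem:base}
Let $\Gamma \subseteq \F^{32}$ be the set of vectors of Hamming weight $3$. Let $A$ consist of the restrictions to $\Gamma$ of linear functions, and let $V_u = \{v : \ip{v,u}=0\}$. This is a gadget of dimension $32$, with $|\Gamma| \leq 2^{13}$, $\dim V_u = 31$ and $\rate(A) \leq 1/128$.
\end{lemma}

\begin{proof}
We have $|\Gamma| = \binom{32}{3} = 4960$ and $\dim A \leq 32$, which gives the numerical claims.

It suffices to treat families of the form $\ell_u = [u=u^*]\,\ell$, with $u^*\in\Gamma$ and $\ell \in \F^{32}$. Let $\{a,b,c\}$ be the support of $u^*$. Define $C_u$ by its bilinear form
$$
x^TC_u\,y \ =\ \ip{\ell,u^*}\cdot\bigl(u_a x_b y_c + u_b x_c y_a + u_c x_a y_b\bigr).
$$
Its entries are linear in $u$, so (G3) holds. Substituting $u$ for either argument gives the same result:
\begin{equation}\label{eq:contract}
u^TC_u\,y \ =\ y^TC_u\,u \ =\ \ip{\ell,u^*}\cdot\bigl(u_bu_c\,y_a + u_cu_a\,y_b + u_au_b\,y_c\bigr).
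\end{equation}
Since $u$ has weight $3$, we have $u_au_bu_c = [u=u^*]$. Setting $y=u$ in \eqref{eq:contract} therefore gives
\begin{equation}\label{eq:corner}
u^TC_u\,u \ =\ 3\ip{\ell,u^*}\,u_au_bu_c \ =\ \ip{\ell_u,u}.
\end{equation}

Fix $u$, and extend $z_1=u$ to a basis $z_1,\ldots,z_{32}$ of $\F^{32}$. Define a symmetric matrix $S_u$ by the values of its bilinear form on this basis:
$$
z_1^TS_uz_j = z_j^TS_uz_1 = u^TC_uz_j \quad (j \geq 1), \qquad z_j^TS_uz_j = \ip{\ell_u,z_j} \quad (j\geq 2),
$$
with all other values zero. The map $x\mapsto x^TS_ux$ equals $x \mapsto \ip{\diag(S_u),x}$ by Fact~\ref{fact:sym}. It agrees with $x \mapsto \ip{\ell_u,x}$ at $z_1$ by \eqref{eq:corner}, and at the other basis vectors by definition. Hence $\diag(S_u)=\ell_u$.

Put $G_u = S_u+C_u$, so that (G1) holds. By \eqref{eq:contract} and the definition of $S_u$, we have $u^TG_u=0$ and $G_uu=0$. Thus all rows and columns of $G_u$ lie in $V_u$, which is (G2).
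\end{proof}

\subsubsection{Tensor Powers}

\begin{lemma}\label{lem:tensor}
Let $(\Gamma,A,(V_u))$ be a gadget of dimension $q$, and let $1\leq r\leq k$. Then the set $\Gamma^k$, the code $A^{k,r}$ and the subspaces
$$
V'_{u} = \Th_{k-r+1}(V_{u_1},\ldots,V_{u_k}), \qquad u=(u_1,\ldots,u_k) \in \Gamma^k,
$$
form a gadget of dimension $q^k$.
\end{lemma}

\begin{proof}
The families $\ell_u = \ell^{1}_{u_1}\otimes\cdots\otimes\ell^{k}_{u_k}$, where each $\ell^a$ is a family for the given gadget, span all families. Let $C^a$ and $G^a$ be the matrices that the given gadget provides for $\ell^a$. By Fact~\ref{fact:sym}, the matrix
$$
S_u \ =\ \bigotimes_{a=1}^k \bigl(C^a_{u_a}+G^a_{u_a}\bigr)
$$
is symmetric and has diagonal $\ell_u$. Expand it as $S_u = \sum_{B\subseteq[k]} P_{B,u}$, where $P_{B,u}$ takes the factor $C^a_{u_a}$ for $a \in B$ and the factor $G^a_{u_a}$ for $a\notin B$. Set
$$
G_u = \sum_{|B|<r}P_{B,u}, \qquad C_u=\sum_{|B|\geq r}P_{B,u}.
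$$
Then (G1) holds.

Suppose that $|B|<r$. Then $P_{B,u}$ is a sum of matrices $(\bigotimes_a v_a)(\bigotimes_a v'_a)^T$ with $v_a,v'_a\in V_{u_a}$ for all $a \notin B$. There are at least $k-r+1$ such indices $a$, so $P_{B,u} \in V'_u\otimes V'_u$. This proves (G2).

Suppose that $|B|\geq r$. Then each entry of $P_{B,u}$ has the form $\phi_1(u_1)\cdots\phi_k(u_k)$, with $\phi_a\in A$ for all $a\in B$. As a function of $u$, it lies in $A^{k,r}$. This proves (G3).
\end{proof}

In the base gadget, the rate is smaller than the fraction of dimensions that $V_u$ omits. A threshold between the two makes both the rate and the relative dimension of $V_u$ exponentially small.

\begin{corollary}\label{cor:gadget}
For every integer $b\geq1$ there is a gadget of dimension $q=2^{1600b}$ with
$$
\dim V_u\leq 2^{1599b}, \qquad \rate(A)\leq 2^{-b}, \qquad |\Gamma|\leq 2^{4160b}.
$$
\end{corollary}

\begin{proof}
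Apply Lemma~\ref{lem:tensor} to the base gadget, with $r=5b$ and $k=64r=320b$. The dimension is $32^k=2^{1600b}$, and the index set has size at most $2^{13k} = 2^{4160b}$. By Facts~\ref{fact:threshold} and~\ref{fact:chernoff},
$$
\frac{\dim V_u}{q} = \Pr[\Bin(k,1/32)<r]\leq e^{-r/4}, \qquad \rate(A) \leq \Pr[\Bin(k,1/128)\geq r]\leq e^{-r/6}.
$$
Both are at most $e^{-5b/6}\leq 2^{-b}$.
\end{proof}

\subsection{Iteration}\label{sec:iterate}

We now allow arbitrary decoders, and we consider spaces of functions that need not be linear.

\begin{definition}[Scheme]
Let $E$ be a vector space of functions $\F^n\to\F$. A \emph{scheme} for $E$ with index set $U$, code $\cA \subseteq \F^U$ and \emph{width} $t$ is a collection of linear maps $\pi_u:\F^n\to\F^t$, for $u \in U$, with the following property. For every family $(f_u)_{u\in U}$ of functions in $E$, there are \emph{decoders} $g_u:\F^t\to\F$ such that, for every $x\in\F^n$, the \emph{error vector}
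$$
\bigl(f_u(x)+g_u(\pi_ux)\bigr)_{u\in U}
$$
lies in $\cA$.
\end{definition}

Decoders for a sum of two families are obtained by adding decoders. So it is again enough to treat a spanning set of families.

For the rest of this subsection, fix $b$ and the gadget $(\Gamma,A,(V_u))$ of Corollary~\ref{cor:gadget}, of dimension $q$. A \emph{$(w,t)$-scheme} is a scheme with index set $\Gamma^w$, code $A^{w,1}$ and width $t$. For a space of functions $E$, let $E\cdot E$ be the span of all products of two functions in $E$.

\begin{lemma}[Products]\label{lem:product}
If $E$ has a $(w,t)$-scheme, then $E\cdot E$ has a $(2w,2t)$-scheme.
\end{lemma}

\begin{proof}
For $(u,v)\in\Gamma^w\times\Gamma^w$, use the map $x \mapsto (\pi_ux,\pi_vx)$. The families $(f_uf'_v)_{u,v}$, where $f$ and $f'$ are families in $E$, span all families in $E\cdot E$. Let $g$ and $g'$ be decoders for $f$ and $f'$, and use the decoder $g_u(\pi_ux)\,g'_v(\pi_vx)$.

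Fix $x$, and let $e, e' \in A^{w,1}$ be the two error vectors. The new error is
$$
f_u(x)f'_v(x) + \bigl(f_u(x)+e_u\bigr)\bigl(f'_v(x)+e'_v\bigr) \ =\ e_u\bigl(f'_v(x)+e'_v\bigr) + f_u(x)\,e'_v .
$$
The first term lies in $A^{w,1}\otimes\F^{\Gamma^w}$, and the second lies in $\F^{\Gamma^w}\otimes A^{w,1}$. By \eqref{eq:sumcode}, their sum lies in $A^{2w,1}$.
\end{proof}

The next lemma is the heart of the proof. The dimension of $E$ is exponential in $d$, while the width is polynomial in $d$.

\begin{lemma}[Iteration]\label{lem:iterate}
Let $\beta=3200$. For every integer $d\geq1$ there are integers
$$
w(d)\leq d^{\beta} \qquad\text{and}\qquad t(d)\leq d^{\beta}q^{1600}
$$
such that every space $E$ of linear forms on $\F^n$ with $\dim E\leq q^d$ has a $(w(d),t(d))$-scheme.
\end{lemma}

\begin{proof}
We use induction on $d$. If $d<1600$, take $w(d)=0$ and $t(d)=q^d$. The single map $\pi$ lists the values of a basis of $E$, padded with zeros, and there is no error.

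Now let $d\geq1600$, and put $d'=d-\lfloor d/1600\rfloor$. Then $1\leq d'\leq(1-1/\beta)d$. Define
$$
w(d)=d+2w(d'), \qquad t(d)=2t(d').
$$
Since $(d')^\beta\leq d^\beta/e$, we get $t(d)\leq d^\beta q^{1600}$ and $w(d)\leq d+(2/e)d^\beta\leq d^\beta$.

Apply Lemma~\ref{lem:tensor} with $k=d$ and $r=1$. This gives a gadget of dimension $q^d$ on $\Gamma^d$, with code $A^{d,1}$ and subspaces $V'_u=V_{u_1}\otimes\cdots\otimes V_{u_d}$. They satisfy
$$
\dim V'_u\leq 2^{1599bd} = q^{\,d-d/1600}\leq q^{d'}.
$$
Choose a linear map $\phi:\F^n\to\F^{q^d}$ such that every form in $E$ can be written as $x\mapsto\ip{\ell,\phi x}$. For $u\in\Gamma^d$, let $E_u$ be the space of the forms $x\mapsto\ip{\ell,\phi x}$ with $\ell\in V'_u$. Then $\dim E_u \leq q^{d'}$. By induction and Lemma~\ref{lem:product}, the space $E_u\cdot E_u$ has a $(2w(d'),2t(d'))$-scheme. Call its maps $\pi_{u,v}$, where $v\in\Gamma^{2w(d')}$.

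We claim that the maps $\pi_{u,v}$ form a $(w(d),t(d))$-scheme for $E$. Let $(f_{u,v})$ be a family in $E$.

First fix $v$, and apply the gadget to the family $(f_{u,v})_u$. By \eqref{eq:gadget}, there are functions $h_{u,v}\in E_u\cdot E_u$ such that
$$
\bigl(f_{u,v}(x)+h_{u,v}(x)\bigr)_{u}\in A^{d,1} \qquad \text{for all } v \text{ and } x .
$$
Next fix $u$, and apply the scheme for $E_u\cdot E_u$ to the family $(h_{u,v})_v$. This gives decoders $g_{u,v}$ such that
$$
\bigl(h_{u,v}(x)+g_{u,v}(\pi_{u,v}x)\bigr)_{v}\in A^{2w(d'),1} \qquad \text{for all } u \text{ and } x .
$$
Add the two errors. By \eqref{eq:sumcode}, the vector $\bigl(f_{u,v}(x)+g_{u,v}(\pi_{u,v}x)\bigr)_{u,v}$ lies in $A^{w(d),1}$.
\end{proof}

\subsection{Rate Reduction}\label{sec:majority}

We could lower the rate to $1/K$ by increasing $b$, but this would multiply the width by a power of $K$. The following lemma costs only a factor $O(\log K)$.

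\begin{lemma}[Majority]\label{lem:majority}
Suppose that $E$ has a scheme with index set $U$, code $\cA$ and width $t$. Let $r\geq1$ and $T=2r-1$. Then $E$ has a scheme with index set $U^T$, code $\cA^{T,r}$ and width $Tt$. Moreover, $\rate(\cA^{T,r})\leq(4\rate(\cA))^r$.
\end{lemma}

\begin{proof}
The bound on the rate follows from Fact~\ref{fact:threshold}, since $\binom{T}{r}\leq4^r$.

For $u=(u_1,\ldots,u_T)$, use the map $x \mapsto (\pi_{u_1}x,\ldots,\pi_{u_T}x)$. It suffices to treat families of the form
$$
f_u=\chi_1(u_1)\cdots\chi_T(u_T)\, f, \qquad \chi_a\in\F^U, \quad f\in E.
$$
For each $a$, apply the given scheme to the family $(\chi_a(v)f)_{v\in U}$. Let $y_a$ be the output of its decoder on $\pi_{u_a}x$. For a fixed $x$, write $\gamma=f(x) \in \F$. Then
$$
y_a=\chi_a(u_a)\,\gamma+c_a(u_a),
$$
where the codeword $c_a\in\cA$ depends on $x$ but not on $u$.

Let $\Maj(z)=\sum_{S\subseteq[T]}\mu_S\prod_{a\in S}z_a$ be the multilinear polynomial over $\F$ that computes the majority of $T$ bits. The new decoder outputs
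$$
g_u \ =\ \sum_{S\subseteq[T]}\mu_S\prod_{a\in S}y_a\prod_{a\notin S}\chi_a(u_a).
$$
Substituting for $y_a$ and expanding gives
\begin{equation}\label{eq:maj}
g_u \ =\ \sum_{B\subseteq[T]}\nu_B\prod_{a\in B}c_a(u_a)\prod_{a\notin B}\chi_a(u_a), \qquad \nu_B=\sum_{S\supseteq B}\mu_S\,\gamma^{|S|-|B|},
\end{equation}
with the convention $0^0=1$.

The number $\nu_B$ is the coefficient of $\prod_{a\in B}z_a$ in the multilinear polynomial $\Maj(\gamma+z_1,\ldots,\gamma+z_T)$. By M\"obius inversion, it is the sum of the values of this polynomial at all $z\in\F^T$ supported in $B$. If $|B|<r$, each of these $2^{|B|}$ values equals $\gamma$. Hence $\nu_\emptyset=\gamma$, and $\nu_B=0$ for $0<|B|<r$.

So the term $B=\emptyset$ of \eqref{eq:maj} equals $f_u(x)$. Every other nonzero term has $|B|\geq r$ and lies in $\cA^{T,r}$.
\end{proof}

\subsection{Combining the Lemmas}\label{sec:combine}

Below, every $O(1)$ is an absolute constant. Since $1/\eps\geq2$, constant factors can be absorbed into powers of $1/\eps$.

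\begin{proposition}\label{prop:params}
Let $n \geq 2$, $K\geq2$ and $0<\eps\leq1/2$. There are a number $\lambda\in[0,\log n]$ and a choice of $b$ for which the space of all linear forms on $\F^n$ has a $(w,t)$-scheme with
$$
w\cdot\rate(A)\leq\frac{2^{-\lambda}}{4K}, \qquad t+w|\Gamma|\leq n^\eps(K/\eps)^{O(1)}, \qquad \log|\Gamma^w|\leq\eps^{-O(1)}(\lambda+\log K).
$$
\end{proposition}

\begin{proof}
Let $\kappa=1600^2$, and set
$$
d=\lceil\kappa/\eps\rceil, \qquad \lambda=\frac{\log n}{d}, \qquad b=\bigl\lceil\lambda+\log(4Kd^\beta)\bigr\rceil .
$$
Then $q^d\geq2^{bd}\geq n$, so Lemma~\ref{lem:iterate} gives a $(w,t)$-scheme with $w\leq d^\beta$ and $t\leq d^\beta2^{\kappa b}$. The first bound follows from $\rate(A)\leq2^{-b}$. For the second, use $|\Gamma|\leq2^{\kappa b}$ and $\kappa\lambda\leq\eps\log n$ to get
$$
t+w|\Gamma| \ \leq\ 2d^\beta2^{\kappa b} \ \leq\ 2d^\beta\, n^\eps\,(8Kd^\beta)^\kappa .
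$$
For the third, $\log|\Gamma^w|\leq4160\,b\,d^\beta$, and $b\leq\lambda+\log K+O(\log d)$.
\end{proof}

\begin{proposition}\label{prop:amplified}
Let $n \geq 2$, $K\geq2$ and $0<\eps\leq1/2$. The space of all linear forms on $\F^n$ has a scheme with index set $U$, code $\cA$ and width $t$ such that
$$
\rate(\cA)\leq\frac1{2K}, \qquad t\leq n^\eps\eps^{-O(1)}\log K, \qquad \log|U|\leq\eps^{-O(1)}\log(nK).
$$
\end{proposition}

\begin{proof}
Start from the $(w,t_0)$-scheme of Proposition~\ref{prop:params}, with $K$ replaced by $2$. By Fact~\ref{fact:threshold}, it satisfies
$$
4\rate(A^{w,1})\leq2^{-(1+\lambda)}, \qquad t_0\leq n^\eps\eps^{-O(1)}, \qquad \log|\Gamma^w|\leq\eps^{-O(1)}(1+\lambda).
$$
Apply Lemma~\ref{lem:majority} with $r=\lceil\log(2K)/(1+\lambda)\rceil$. The rate becomes at most $2^{-(1+\lambda)r}\leq1/(2K)$. The width is at most $2rt_0$, and $r\leq3\log K$. Finally,
$$
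\log|U| \ \leq\ 2r\,\eps^{-O(1)}(1+\lambda) \ \leq\ \eps^{-O(1)}\bigl(\log(2K)+1+\lambda\bigr) \ \leq\ \eps^{-O(1)}\log(nK). \qedhere
$$
\end{proof}

To apply a scheme with index set $U$ to a matrix with $m\geq|U|$ rows, we split the rows into groups of size $|U|$, padding the last group with zero rows. There are at most $2m/|U|$ groups. A query $i$ is then a pair consisting of a group and an index $u\in U$. Each group has its own decoders and its own error vector, but all groups share the maps $\pi_u$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the $(w,t)$-scheme of Proposition~\ref{prop:params}, and let $U=\Gamma^w$. If $C$ is large enough, the hypothesis on $m$ gives $m\geq2Kt|U|$. Fix a basis of $A$. The data structure is given in Protocol~\ref{prot:ds}.

\begin{Protocol}
\textbf{Pre-processing of $X$.}
\begin{enumerate}[nosep]
\item Store $\pi_uX$ for every $u\in U$.
\item For each group, write its error vector as $e=e_1+\cdots+e_w$, where $e_a$ is a codeword of $A$ on every line in direction $a$. For each $a$ and each such line, store the $\dim A$ coefficients of that codeword.
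\end{enumerate}
\textbf{Query $u$ in a given group.}
\begin{enumerate}[nosep]
\item Read $\pi_uX$.
\item Read the coefficients stored for the $w$ lines through $u$, and compute $e(u)$.
\item Output $g_u(\pi_uX)+e(u)$.
\end{enumerate}
\caption{The static data structure}\label{prot:ds}
\end{Protocol}

The output is correct by the definition of the error vector. The probed locations depend only on the query, and there are at most $t+w|\Gamma|\leq n^\eps(K/\eps)^{O(1)}$ of them.

The first table has $t|U|\leq m/(2K)$ bits. Each direction has $|U|/|\Gamma|$ lines, so each group takes $w\cdot\rate(A)\cdot|U|\leq|U|/(4K)$ bits. All groups together take at most $m/(2K)$ bits. The total is at most $m/K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Take the scheme of Proposition~\ref{prop:amplified}. If $C$ is large enough, then $m\geq|U|$. The maps $\pi_u$ and the code $\cA$ do not depend on $M$, so all players know them. Alice and Merlin derive the same decoders from $M$.

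Merlin sends the error vector of each group, using $\dim\cA$ bits per group. The total is at most $2m\cdot\rate(\cA)\leq m/K$ bits. Bob sends $\pi_uX$ and the entry of the error vector that belongs to the query. Alice adds this entry to $g_u(\pi_uX)$. The communication is $t+1 \leq n^\eps\eps^{-O(1)}\log K$.
\end{proof}

\section{Wire Upper Bound for Circuits with Arbitrary Gates}\label{sec:circuits}

In this model a gate may compute any Boolean function of any number of inputs, and the cost of a circuit is its number of wires.

\subsection{Previous Results}

With parity gates only, most $m\times n$ operators need $\Omega(mn/\log m)$ wires when $m \geq n$, by counting \cite{Lup56}. Jukna and Schnitger \cite{JS10} showed, for $m=n$, that this bound persists in depth $2$ if only one of the two layers may be non-linear. For unrestricted gates, Ko \cite{Ko25} proved a lower bound of $\Omega(n\log^{1/d}n)$ in depth $d$, for $m=O(n)$. Counting gives $\Omega(m\log n)$ in every depth for exact computation (Proposition~\ref{prop:counting}).

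\subsection{Our Result}

\begin{theorem}\label{thm:circuit}
There is a constant $C$ such that, for $n\geq4$ and $m\geq2^{(\log n)^C}$, every $M\in\F^{m\times n}$ is computed by a circuit with arbitrary gates that has at most $m(\log n)^C$ wires.
\end{theorem}

Table~\ref{tab:summary} compares our bounds with the lower bounds.

\begin{table}[H]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
 & Linear, lower bound & Arbitrary, lower bound & Our Result \\ \hline
Probes per query, $s=m/\log n$ & $n/\polylog(n)$ & $\Omega(\log n)$ & $\polylog(n)$ \\
Wires per output & $n/\polylog(n)$ & $\Omega(\log n)$ & $\polylog(n)$ \\ \hline
\end{tabular}
\caption{The complexity of most operators, for $m=2^{(\log n)^C}$ and a large constant $C$}\label{tab:summary}
\end{table}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Take the scheme of Proposition~\ref{prop:amplified} with $K=n$ and $\eps=1/\log n$. Its index set is $U=\Gamma^{wT}$ and its code is $\cA=(A^{w,1})^{T,r}$, which has rate at most $1/(2n)$. The quantities $w|\Gamma|$, $T$, $\log|U|$ and the width $t$ are all at most $\polylog(n)$. For $C$ large enough we have $m\geq n|U|$.

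Extend a basis of $A$ to a basis of $\F^\Gamma$, and form the product basis of $\F^U$. By two applications of Fact~\ref{fact:threshold}, the code $\cA$ is spanned by a subset of this basis.

The circuit first computes all bits of all $\pi_uX$. This takes at most $nt|U|\leq mt$ wires. Each group of rows is then handled in three steps.
\begin{enumerate}
\item Compute the coefficients of the error vector in the product basis. Only $\dim\cA\leq|U|/(2n)$ of them can be nonzero. Each is a function of $X$, so it needs one gate with $n$ wires.
\item Convert these coefficients to the entries of the error vector, one direction at a time. This takes $wT$ layers of $|U|$ gates, each of fan-in at most $|\Gamma|$.
\item Compute each output from $\pi_uX$ and one entry of the error vector, using $t+1$ wires.
\end{enumerate}
Each group uses $|U|\cdot\polylog(n)$ wires, and there are at most $2m/|U|$ groups.
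\end{proof}

\section{Online Matrix-Vector Multiplication}

The idea is to evaluate each decoder by one table lookup, which replaces $n$ multiplications. The accumulated error is a codeword, so it can be recovered from a few rows that we compute directly.

\begin{proof}[Proof of Theorem~\ref{thm:omv}]
Let $n=\lceil2^{(\log N)^\delta}\rceil$, where $\delta$ is fixed below. Take the scheme of Proposition~\ref{prop:amplified} with $K=n$ and $\eps=1/\log n$. Then $t$ and $\log|U|$ are at most $\polylog(n)$, and $\rate(\cA)\leq1/(2n)$.

\medskip\noindent\emph{Constructing the scheme.}
The maps $\pi_u$ and the code $\cA$ were defined by an explicit recursion. It involves only linear algebra in spaces of dimension at most $\max\{q^d,|U|\} \leq 2^{\polylog(n)}$. So we can compute all $\pi_u$ and a parity-check matrix of $\cA$ in time $2^{\polylog(n)}$. We also compute an information set $I\subseteq U$ of size $\dim\cA$, and the matrix that recovers a codeword from its entries on $I$.

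Given rows $(M_u)_{u\in U}$ in $\F^n$, we find the truth tables of decoders by solving a linear system. For each parity check $p$ and each $x \in \F^n$, we require
$$
\sum_{u \in U}p_u\bigl(\ip{M_u,x}+g_u(\pi_ux)\bigr)=0.
$$
A solution exists by the definition of a scheme. The left side is a polynomial of degree at most $t$ in $x$, because $g_u$ has $t$ inputs and $\pi_u$ is linear. Such a polynomial vanishes everywhere if it vanishes at all $x$ of Hamming weight at most $t$. It is therefore enough to impose at most $|U|(n+1)^t$ equations on $|U|2^t$ unknowns. This also takes time $2^{\polylog(n)}$.

Choose $\delta>0$ small enough that all these running times, as well as $|U|$ and $2^t$, are $N^{o(1)}$.

\medskip\noindent\emph{Pre-processing.}
Split the rows of $M$ into groups of size $|U|$, and the columns into blocks of size $n$, padding with zeros. For each group and each block $j$, compute and store the truth tables $g_{u,j}$ for the corresponding submatrix. This takes time $N^{2+o(1)}$.

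\medskip\noindent\emph{Multiplying by $X$.}
Let $X_j$ be the $j$-th block of $X$. First compute $\pi_uX_j$ for all $u$ and $j$, in time $N^{1+o(1)}$. Each of these values fits in one word. Then do the following for each group, where $y \in \F^U$ denotes the part of $MX$ that belongs to the group.
\begin{enumerate}
\item Compute $\tilde y_u=\sum_jg_{u,j}(\pi_uX_j)$ for all $u \in U$, with $O(|U|N/n)$ table lookups. The vector $y+\tilde y$ is a sum of error vectors, so it lies in $\cA$.
\item Compute $y_u$ directly for all $u\in I$, in time $O(|I|N)=O(|U|N/n)$.
\item Recover the codeword $y+\tilde y$ from its entries on $I$, in time $O(|U|^2)$. Add $\tilde y$ to obtain $y$.
\end{enumerate}
There are $O(N/|U|)$ groups, so the total time is $O(N^2/n)+N^{1+o(1)}=O(N^2/n)$.
\end{proof}

\appendix

\section{Omitted Proofs}

We first prove the lower bounds against which our results are measured. The first proposition collects counting arguments of a standard kind; compare \cite{JS10,Dru12}.

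\begin{proposition}\label{prop:counting}
Let $n$ be large, $m \geq n$ and $s\leq m/2$. Each of the following holds for all but a $2^{-mn/4}$ fraction of the matrices $M\in\F^{m\times n}$.
\begin{enumerate}[label=(\alph*),nosep]
\item A data structure with linear pre-processing needs $t\geq n/(4\log(s+1))$.
\item An arbitrary data structure needs $t\geq\log n-\log\log m-O(1)$.
\item If $m\leq2^{\sqrt n}$, then a circuit with arbitrary gates needs more than $(m\log n)/8$ wires.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Run query $i$ on $X=0$. Whenever the probed linear forms all vanish at $X$, the query behaves in the same way and returns $0$. So $M_i$ is a sum of at most $t$ stored forms. At most $2^{sn}(s+1)^{tm}$ matrices have this property. If the stated bound fails, this number is at most $2^{3mn/4}$.

(b) The matrix is determined by the memory contents for the $n$ unit vectors and by the $m$ decision trees. These take at most $sn+m2^t(\lceil\log s\rceil+1)$ bits. This is at most $3mn/4$ unless $2^t(\lceil\log s\rceil+1)>n/4$.

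(c) Suppose that there are at most $W=(m\log n)/8$ wires. After removing unused gates, there are at most $W+m$ gates. At most $m/4$ of them have fan-in above $\frac12\log n$. Record the graph, the values of these gates on the $n$ unit vectors, and the truth tables of all other gates. This determines $M$, and it takes at most $mn/4+O(m\sqrt n\log n)\leq mn/2$ bits.
\end{proof}

The next proposition is Ko's lower bound for the game \cite{Ko25}, with explicit constants and a different proof.

\begin{proposition}\label{prop:gamelb}
Every protocol for the Multiphase Communication Game has $t\geq\min\{n,\log(m/s)-1\}$.
\end{proposition}

\begin{proof}
Suppose that $t<n$, and restrict $X$ and the rows of $M$ to their first $t+1$ coordinates. For each $M$, Merlin's advice is a function from $\F^{t+1}$ to $\{0,1\}^s$. There are at most $2^{s2^{t+1}}$ such functions.

Fix one of them, and fix $i$. For each of the at most $2^t$ transcripts $\tau$, let $b_\tau(X) \in \{0,1\}$ indicate that Bob's messages in $\tau$ are consistent with $X$, $i$ and the advice for $X$. Suppose that $M$ has this advice function. Then
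$$
(-1)^{\ip{M_i,X}}=\sum_\tau a_\tau\, b_\tau(X),
$$
where $a_\tau$ is Alice's output, as a sign, if her messages in $\tau$ are consistent with $M$ and $i$, and $a_\tau=0$ otherwise. Distinct characters are linearly independent over the reals, so at most $2^t$ values of $M_i$ are possible.

Counting all matrices gives $2^{(t+1)m}\leq2^{s2^{t+1}}\cdot2^{tm}$. Hence $m\leq s2^{t+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The lower bound is Proposition~\ref{prop:gamelb}. Bob can always send $X$, so $t \leq n$. For the other upper bound, apply Theorem~\ref{thm:game} with $K=m/s$ and $\eps=1/\log n$, and take $C'=C+2$. The assumptions give $\log m\geq2(\log n)^{C+1}$ and $\log m\geq2(\log n)^C\log K$. Together these imply $\log m \geq (\log n)^C \log(nK)$, as the theorem requires.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:other}]
(a) A rank factorization writes the answer to query $i$ on input $Y$ as $\ip{M_i,X(Y)}$, with $X(Y)\in\F^n$. Apply \eqref{eq:ours} to $X(Y)$.

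(b) Let $C$ be the constant of Theorem~\ref{thm:main}, which we may take to be an integer. Split the sets into at most $2m/m_1$ groups of size $m_1=2^{\lceil\log n\rceil^{C+2}}$, and let $J=\log m_1+1$.

Let $M_i$ be one of the sets, and let $R\subseteq[n]$ be uniformly random. If $M_i$ meets $X$, then $|M_i\cap X\cap R|$ is odd with probability $1/2$. Otherwise it is zero. By a union bound, for each $X$ and each group there are sets $R_1,\ldots,R_J$ with the following property: a set $M_i$ of the group meets $X$ exactly when $|M_i\cap X\cap R_j|$ is odd for some $j$.

For each group, store the data structure of Theorem~\ref{thm:main} for each of the $J$ inputs $X\cap R_j$, with $\eps=1/\log n$ and $K=2J\log n$. The hypothesis of the theorem holds for large $n$. A query returns the OR of $J$ answers, and it does not need to know the sets $R_j$. The query time is $\polylog(n)$, and the space is at most $(2m/m_1)\cdot Jm_1/K=m/\log n$.
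\end{proof}

\end{document}
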